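\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Monochromatic Triples Whose Pairwise Sums Are Squares}
\author{Claude}
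\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite colouring of the positive integers contains three distinct integers of one colour, any two of which add up to a square. This extends the theorem of Khalfalah and Szemer\'edi from pairs to triples. The number of triples we find has the correct order of magnitude, and the squares may be replaced by the values of any quadratic with positive leading coefficient which takes an even value. The main ingredient is a correlation estimate for bounded sequences evaluated along two ternary quadratic forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fourier analysis is well suited to finding two integers of the same colour whose sum is a square. Khalfalah and Szemer\'edi \cite{KS} used it to show that every finite colouring of the positive integers contains such a pair, answering a question of Roth, Erd\H os, S\'ark\"ozy and S\'os \cite{ESS}. It gives much less information about three integers which are constrained in pairs, because such triples are very sparse. In this article we count them by exploiting the rational symmetries of the underlying quadratic forms. Our principal result is the following.

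\begin{theorem}\label{squares}
For each $r$ there exists $c_r>0$ with the following property. If $N$ is sufficiently large, then every $r$-colouring of $\{1,\dots,N\}$ has at least $c_rN^{3/2}$ monochromatic triples of distinct integers $x,y,z$ for which
\[
x+y,\qquad y+z,\qquad z+x
\]
are all perfect squares.
\end{theorem}

A triple is determined by its three squares, so there are only $O(N^{3/2})$ triples altogether. The exponent is therefore best possible. One cannot ask for the square roots to share the colour of $x,y,z$, since this already fails for pairs \cite{CGS,GL}.

Erd\H os and Moser asked whether there are arbitrarily large sets of integers in which every two distinct elements have a square sum; see \cite[D15]{Guy}. Such a set of $2r+1$ positive integers yields a monochromatic triple in any $r$-colouring. The known example
\[
\{7442,\ 28658,\ 148583,\ 177458,\ 763442\}
\]
thus deals with two colours. As far as we know, no example with seven elements has been found, and the existence of even one monochromatic triple was open for every $r\geq3$, though we have not seen this question stated in print. Examples of this kind should not be expected to handle all $r$. Under the Bombieri--Lang conjecture their size is bounded, by the uniformity theorem of Caporaso, Harris and Mazur \cite{CHM}.

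The theorem of Khalfalah and Szemer\'edi applies to polynomials other than $t^2$, provided that they take an even value. Colouring by parity shows that this condition is necessary. For quadratics it is also sufficient for triples.

\begin{theorem}[Colouring result]\label{colouring}
Let $\phi\in\Z[t]$ be a quadratic with positive leading coefficient which takes an even value. If $N$ is large in terms of $\phi$ and $r$, then every $r$-colouring of $\{1,\dots,N\}$ has $\gg_{\phi,r}N^{3/2}$ monochromatic triples of distinct integers whose pairwise sums lie in $\phi(\N)$.
\end{theorem}

Positive density alone does not force a square sum, as the class $1\bmod 3$ shows. It does force triples within a suitable residue class.

\begin{theorem}[Density result]\label{density}
Let $\phi$ be as in Theorem \ref{colouring} and let $\delta>0$. There is a residue class $x_0\bmod W$ such that the following holds for all large $N$. Put
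\[
\mathcal X:=\{x\in\Z:\ N/2<x\leq N,\ x\equiv x_0 \bmod W\},
\]
and let $A_1,A_2,A_3\subset\mathcal X$ each have at least $\delta|\mathcal X|$ elements. Then $A_1\times A_2\times A_3$ contains $\gg_{\phi,\delta}N^{3/2}$ triples whose pairwise sums lie in $\phi(\N)$.
\end{theorem}

Our proof uses compactness, and gives no bound for how large $N$ must be. It also leaves the next case open.

\begin{question}
Does every finite colouring of $\N$ contain four distinct integers of one colour whose six pairwise sums are squares?
\end{question}

\subsection{Correlations along ternary quadratic forms}

The results above rest on a statement about two quadratic forms in three variables. Their values are independent, apart from the constraints imposed by size and by congruences. Recall that a form is \emph{isotropic} if it has a non-trivial rational zero.

\begin{theorem}[Correlation estimate]\label{correlation}
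Let $Q_1,Q_2$ be non-singular, non-proportional, integral ternary quadratic forms, with $Q_2$ isotropic. Let $g:\Z\to\C$ be bounded, and suppose that $\sum_{1\leq n\leq X}g(qn+u)=o(X)$ for all integers $q\neq0$ and $u$. Then
\[
\sum_{v\in\{1,\dots,P\}^3}f(Q_1(v))\,g(Q_2(v))=o(P^3),
\]
uniformly over all $f:\Z\to\C$ with $|f|\leq1$.
\end{theorem}

Neither function is assumed to be multiplicative. By the prime number theorem in progressions we may take both to be the Liouville function $\lambda$, extended by $\lambda(-n)=\lambda(n)$ and $\lambda(0)=0$. This gives a case of Chowla's conjecture in several variables; for other cases see \cite{FH,WY}.

\begin{corollary}
For $Q_1,Q_2$ as in Theorem \ref{correlation}, we have $\sum_{v\in\{1,\dots,P\}^3}\lambda\big(Q_1(v)Q_2(v)\big)=o(P^3)$.
\end{corollary}

\subsection{Organisation}

The argument is outlined in \S\ref{sketch}. In \S\ref{bilinear} we treat one special pair of quadratic forms by analytic means. In \S\ref{criterion} we give a criterion which replaces one pair of forms by others, and in \S\ref{pairs} we iterate it to prove Theorem \ref{correlation}. We reduce the count of triples to a congruence problem in \S\ref{control} and solve that problem in \S\ref{local}. Theorems \ref{squares}--\ref{density} are deduced in \S\ref{deduction}.

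\subsection{Notation}

We write $\N$ for the positive integers and $[X]$ for $\N\cap[1,X]$. The condition $d\sim D$ means $D\leq d<2D$. The symbol $\E$ denotes an average over a finite set, or over a period. A sum $\sum^*_{h\bmod d}$ runs over reduced residues. We put $e(\theta):=e^{2\pi i\theta}$ and $\T:=\R/\Z$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. For $f:\Z\to\C$ of finite support, $\hat f(\theta):=\sum_nf(n)e(\theta n)$. The symbols $O$, $o$, $\ll$ and $\gg$ have their usual meanings.

\section{A sketch of the argument}\label{sketch}

Solving for the triple in terms of its square roots leads to the forms
\begin{equation}\label{forms}
X_1(v):=v_2^2+v_3^2-v_1^2,\qquad X_2(v):=v_3^2+v_1^2-v_2^2,\qquad X_3(v):=v_1^2+v_2^2-v_3^2.
\end{equation}
We must estimate $\sum_vf_1(X_1(v))f_2(X_2(v))f_3(X_3(v))$ for arbitrary bounded $f_i$, with $v$ of size $P=N^{1/2}$. Orthogonality writes this as an integral over $\T^3$ of three Fourier transforms and three Weyl sums. Even with square-root cancellation in all six factors, the integrand has size $N^{9/4}$, which far exceeds the expected answer.

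We use symmetry instead. On writing $v_2=\xi+\eta$ and $v_3=\xi-\eta$, we have
\begin{equation}\label{coordinates}
X_1=2\xi^2+2\eta^2-v_1^2,\qquad X_2=v_1^2-4\xi\eta,\qquad X_3=v_1^2+4\xi\eta.
\end{equation}
The rational maps $\gamma:(\xi,\eta)\mapsto(\mu\xi,\eta/\mu)$ preserve $X_2$ and $X_3$. Many of them send a typical integer point to another integer point of similar size. Cauchy--Schwarz therefore removes $f_2$ and $f_3$, and leaves correlations between $f_1\circ X_1$ and $f_1\circ X_1\circ\gamma$. This step is modelled on the orthogonality criterion of K\'atai \cite{Ka} and Bourgain, Sarnak and Ziegler \cite{BSZ}, and on its use with binary norm forms by Frantzikinakis and Host \cite{FH}; see also Green and Sawhney \cite{GS}.

We now have two ternary forms $Q_1,Q_2$, which we view as conics. Any sufficiently large group of symmetries of $Q_1$ lets us replace the pair $(Q_1,Q_2)$ by pairs $(Q_2\circ\gamma,Q_2)$. The number of functions does not fall, but we may choose the group so that the new conics meet more closely than the old ones. A torus fixing a rational point of $Q_2$ produces conics with a common rational point. A second torus makes them tangent there. Two unipotent groups then raise the order of contact to four, at which stage the forms are
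\[
a^2+bs\qquad\text{and}\qquad a^2+bs+cb^2.
\]

For this last pair we are summing $f(n)g(n+cb^2)$ subject to $n\equiv a^2\pmod b$. We expand the congruence into additive characters of conductor $d\mid b$. When $b/d$ is large, Weyl's inequality and the large sieve suffice. When $b/d$ is bounded, we use the independence of the residues of $n$ modulo small primes dividing $d$. The latter idea is taken from Tao's work on Chowla's conjecture \cite{Tao}, and we implement it with a simple version of the trace method of Helfgott and Radziwi\l\l\ \cite{HR}.

It follows that each $f_i$ may be replaced by its averages over long progressions of bounded modulus. As in \cite{KS}, we finish by passing to a residue class which removes the influence of the small primes.

\section{A bilinear estimate}\label{bilinear}

Fix integers $c\neq0$, $M\geq1$, $a_0$ and $b_0$, a real number $H\geq1$, an interval $I\subset[1/H,H]$ and a smooth compactly supported function $\chi:\R\to[0,1]$. Implicit constants in this section may depend on these data. Let $f,g:\Z\to[-1,1]$ be supported on $[-HP^2,HP^2]$, and put
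\begin{equation}\label{S}
S:=\sum_{a\equiv a_0\ (M)}\chi(a/P)\sum_{\substack{b\equiv b_0\ (M)\\ b/P\in I}}\ \sum_{n\equiv a^2\ (b)}f(n)\,g(n+cb^2).
\end{equation}
Define the major arcs
\[
\Maj(R):=\{\theta\in\T:\ \|q\theta\|\leq R/P^2\text{ for some }q\in[R]\}.
\]
They have measure at most $2R^2/P^2$.

\begin{proposition}[Major arc control]\label{major control}
For every $\eps>0$ there exists $R$ such that, for all large $P$ and all $f,g$ as above,
\[
|S|\leq\eps P^3+RP\sup_{\theta\in\Maj(R)}|\hat g(\theta)|.
\]
\end{proposition}

We use the following standard estimates. The first two are \cite[Lemmas A.11 and A.4]{GT}, and the third is the large sieve inequality \cite[Chapter 7]{IK}.

\begin{lemma}\label{standard}
Let $0<\delta\leq1/2$ and $X\geq1$.
\begin{enumerate}
\item[(i)] If $|\sum_{k\in J}e(\theta k^2+\beta k)|\geq\delta X$ for an interval $J$ of at most $X$ integers, then $\|q\theta\|\ll\delta^{-O(1)}X^{-2}$ for some positive integer $q\ll\delta^{-O(1)}$.
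\item[(ii)] If $0<\eps\leq\delta/100$ and $\|\theta m\|\leq\eps$ for at least $\delta X$ integers $m\in[X]$, then $\|q\theta\|\ll\eps\delta^{-O(1)}X^{-1}$ for some positive integer $q\ll\delta^{-O(1)}$.
\item[(iii)] If $F$ is supported on an interval of length $X$, then for any $\theta$ and $D$ we have
\[
\sum_{d\leq D}\ \sideset{}{^*}\sum_{h\bmod d}|\hat F(\theta+h/d)|^2\ll(X+D^2)\sum_n|F(n)|^2.
\]
\end{enumerate}
\end{lemma}

We begin by detecting the congruence in \eqref{S}. Put
\[
\sigma(\theta):=\frac1P\sum_{a\equiv a_0\ (M)}\chi(a/P)e(-\theta a^2),\qquad
\rho_d(n):=\sideset{}{^*}\sum_{h\bmod d}\sigma(h/d)\,e(hn/d).
\]
Let $\omega(b):=P/b$ if $b\equiv b_0\pmod M$ and $b/P\in I$, and let $\omega(b):=0$ otherwise. The indicator of $b\mid m$ equals $b^{-1}\sum_{d\mid b}\sum^*_{h\bmod d}e(hm/d)$. Hence
\begin{equation}\label{expansion}
S=\sum_{d,k\geq1}\omega(dk)\,T(d,k),\qquad T(d,k):=\sum_n\rho_d(n)f(n)g(n+cd^2k^2).
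\end{equation}
Only $d\leq HP$ contribute.

\begin{lemma}[Mean square bound]\label{mean square}
For $d\leq HP$ we have $\E_n|\rho_d(n)|^2=\sum^*_{h\bmod d}|\sigma(h/d)|^2\ll1$. In particular $T(d,k)\ll P^2$.
\end{lemma}

\begin{proof}
Write $a=a_0+Mj$ and apply Poisson summation to each class of $j$ modulo $d$. This gives
\[
|\sigma(h/d)|\leq\frac1{Md}\sum_{l\in\Z}\Big|\hat\chi\Big(\frac{lP}{Md}\Big)\Big|\,\Big|\sum_{j\bmod d}e\Big(\frac{lj-h(a_0+Mj)^2}{d}\Big)\Big|,
\]
where $\hat\chi$ is the Fourier transform on $\R$. Since $h$ is coprime to $d$, the Gauss sum is $O(d^{1/2})$. Since $P/(Md)\gg1$, the values of $|\hat\chi|$ have sum $O(1)$. Thus $\sigma(h/d)\ll d^{-1/2}$.
\end{proof}

\subsection{Long sums over $k$}

Let $D\leq HP$ be a power of two and put $K:=P/D$. Write $S_D$ for the part of \eqref{expansion} with $d\sim D$, and set
\[
V(\theta):=\bigg(\sum_{d\sim D}\Big|\sum_k\omega(dk)e(\theta cd^2k^2)\Big|^2\bigg)^{1/2}.
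\]
Each inner sum is $O(K)$, so $V(\theta)\ll D^{1/2}K$.

\begin{lemma}[Minor arc estimate]\label{minor}
There is a constant $C\geq1$ such that if $0<\delta\leq1/2$ and $K\geq\delta^{-C}$, then $V(\theta)\leq\delta D^{1/2}K$ for all $\theta\notin\Maj(\delta^{-C})$.
\end{lemma}

\begin{proof}
Suppose that $V(\theta)>\delta D^{1/2}K$. Then the inner sum has modulus at least $\delta K/2$ for $\gg\delta^2D$ values of $d$. For each of these, detect the congruence $dk\equiv b_0\pmod M$ with additive characters, remove the monotone weight $P/(dk)$ by partial summation, and apply Lemma \ref{standard}(i). By the pigeonhole principle we obtain a single positive integer $q\ll\delta^{-O(1)}$ and a set $\mathcal D$ of $\gg\delta^{O(1)}D$ integers $d\sim D$ such that
\[
\|q\theta d^2\|\ll\delta^{-O(1)}K^{-2}\qquad(d\in\mathcal D).
\]
A positive integer $m$ has $O(m^{3/2})$ representations as a sum of five squares. Hence the sums $d_1^2+\dots+d_5^2$ with $d_i\in\mathcal D$ take $\gg\delta^{O(1)}D^2$ distinct values $m\leq20D^2$. Each satisfies $\|q\theta m\|\ll\delta^{-O(1)}K^{-2}$. If $C$ is large enough, Lemma \ref{standard}(ii) applies. It gives $q'\ll\delta^{-O(1)}$ with $\|q'q\theta\|\ll\delta^{-O(1)}(KD)^{-2}$. As $KD=P$, we have $\theta\in\Maj(\delta^{-C})$ for large enough $C$.
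\end{proof}

\begin{corollary}\label{dyadic}
If $0<\delta\leq1/2$ and $K\geq\delta^{-C}$, then
\[
S_D\ll\delta P^3+\delta^{-2C}D^{-1/2}P\sup_{\theta\in\Maj(\delta^{-C})}|\hat g(\theta)|.
\]
\end{corollary}

\begin{proof}
Apply Fourier inversion to $g$, and then Cauchy--Schwarz in $d$. This gives
\[
|S_D|\leq\int_\T U(\theta)V(\theta)|\hat g(\theta)|\,d\theta,\qquad U(\theta)^2:=\sum_{d\sim D}\big|\widehat{\rho_df}(-\theta)\big|^2.
\]
Parseval's identity and Lemma \ref{mean square} show that $\int U^2\ll DP^2$ and $\int|\hat g|^2\ll P^2$. By Lemma \ref{minor}, the complement of $\Maj(\delta^{-C})$ contributes $\ll\delta D^{1/2}K\cdot D^{1/2}P\cdot P=\delta P^3$.

We also have $\widehat{\rho_df}(-\theta)=\sum^*_h\sigma(h/d)\hat f(h/d-\theta)$. By Cauchy--Schwarz, Lemma \ref{mean square} and the large sieve,
\[
U(\theta)^2\ll\sum_{d\sim D}\ \sideset{}{^*}\sum_{h\bmod d}|\hat f(h/d-\theta)|^2\ll P^4.
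\]
The major arcs therefore contribute $\ll\delta^{-2C}P^{-2}\cdot P^2\cdot D^{1/2}K\cdot\sup_{\Maj(\delta^{-C})}|\hat g|$, as required.
\end{proof}

\subsection{Bounded values of $k$}

In the remaining range we find cancellation without any assumption on $\hat g$.

\begin{lemma}[Small prime estimate]\label{small primes}
For each fixed $k$ we have $\sum_{d\leq HP}|T(d,k)|=o(P^3)$, uniformly in $f$ and $g$.
\end{lemma}

\begin{proof}
Implicit constants may now depend on $k$. Put $c':=ck^2$. Multiplying $\rho_d$ by a constant of modulus one, we obtain a function $w_d$ with
\[
T_d:=|T(d,k)|=\sum_nw_d(n)f(n)g(n+c'd^2).
\]

Let $Z$ be large, and take $P$ large in terms of $Z$. Let $\nu(d)$ count the primes $p\leq Z$ which divide $d$ exactly once, and put $L:=\sum_{p\leq Z}(p-1)/p^2$. By the Chinese remainder theorem, the periodic function $\nu$ has mean $L$ and variance at most $L$. Since $T_d\ll P^2$, it follows that
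\begin{equation}\label{turan}
\sum_{d\leq HP}T_d=\frac1L\sum_{p\leq Z}\ \sum_{\substack{m\leq HP/p\\ p\nmid m}}T_{mp}+O\big(P^3L^{-1/2}\big).
\end{equation}
Fix a power of two $B\leq Z$ and an integer $m\leq HP/B$. Let $\mathcal P$ be the set of primes $p\sim B$ which occur together with $m$ in \eqref{turan}. We claim that
\begin{equation}\label{claim}
\sum_{p\in\mathcal P}T_{mp}\ll P^2B^{11/12},
\end{equation}
with a constant independent of $Z$. Summing over $m$ and $B$ then shows that the double sum in \eqref{turan} is $O(P^3)$. The lemma follows on letting $Z\to\infty$.

To prove \eqref{claim} we first truncate the weights. For $p\in\mathcal P$, regard $w_{mp}$ as a function on $\Z/m\Z\times\Z/p\Z$, and let $E_p$ denote averaging over the second coordinate. Every frequency $h/(mp)$ of $w_{mp}$ has $p\nmid h$, so $E_pw_{mp}=0$. Let $w'$ agree with $w_{mp}$ where $|w_{mp}|\leq B^{1/12}$, and let it vanish elsewhere. Put $\tilde w_p:=w'-E_pw'$. By Lemma \ref{mean square},
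\[
|\tilde w_p|\leq2B^{1/12},\qquad E_p\tilde w_p=0,\qquad \E_n|w_{mp}-\tilde w_p|\leq2\,\E_n|w_{mp}-w'|\ll B^{-1/12}.
\]
Replacing each $w_{mp}$ by $\tilde w_p$ thus alters the left side of \eqref{claim} by $O(P^2B^{11/12})$. It remains to bound
\[
\Sigma:=\sum_n\sum_{p\in\mathcal P}\tilde w_p(n)f(n)g(n+c'm^2p^2).
\]

Put $J:=B^2$. For each $n$ let $Y_n$ be the matrix with rows indexed by $j\in[J]$ and columns by $|j'|\leq(1+4|c'|)J$, defined as follows. Its $(j,j+c'p^2)$ entry is $\tilde w_p(n+m^2j)$ for $p\in\mathcal P$, and its other entries are zero. Averaging over the shifts $n\mapsto n+m^2j$ gives
\[
\Sigma=\frac1J\sum_n\sum_{j,j'}Y_n(j,j')f(n+m^2j)g(n+m^2j').
\]
The inner sum is $O(J\|Y_n\|_{\mathrm{op}})$. It vanishes unless $n\ll P^2$, because $m^2J\ll P^2$. The matrix $Y_n$ is periodic in $n$, with period $m\prod_{p\in\mathcal P}p\leq P^2$. Hence
\[
\Sigma\ll P^2\,\E_n\|Y_n\|_{\mathrm{op}}\leq P^2\Big(\E_n\tr\big((Y_nY_n^*)^3\big)\Big)^{1/6}.
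\]

Expand the trace. Each term is determined by a starting row $j\in[J]$ and six primes $p_1,\dots,p_6\in\mathcal P$. It is a product of six factors $\tilde w_{p_i}(n+m^2j_i)$ or their conjugates, where the $j_i$ do not depend on $n$. Given $n\bmod m$, the residues of $n$ modulo the primes of $\mathcal P$ are independent and uniform. The term therefore has mean zero if some prime appears exactly once. The other sextuples involve at most three distinct primes, so there are $O(B^3)$ of them. Thus
\[
\E_n\tr\big((Y_nY_n^*)^3\big)\ll J\cdot B^3\cdot B^{1/2}=B^{11/2},
\]
and \eqref{claim} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{major control}]
Let $R_0\geq2^{8C}$ be a large constant. We divide the sum $S=\sum_DS_D$ into three ranges.

For $D<R_0$, apply Corollary \ref{dyadic} with $\delta=1/R_0$. These terms total
\[
\ll P^3R_0^{-1}\log R_0+R_0^{2C}P\sup_{\Maj(R_0^C)}|\hat g|.
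\]
For $R_0\leq D\leq P/R_0$, apply it with $\delta=\min(D,K)^{-1/(8C)}$ and use the trivial bound $\hat g\ll P^2$. This gives $S_D\ll(\delta+D^{-1/4})P^3\ll\delta P^3$, so these terms total $O(R_0^{-1/(8C)}P^3)$. For $D>P/R_0$ only values $k\leq HR_0$ occur, and these terms total $o(P^3)$ by Lemma \ref{small primes}. The result follows on taking $R_0$ large in terms of $\eps$.
\end{proof}

\section{An abstract orthogonality criterion}\label{criterion}

We shall apply Cauchy--Schwarz several times, using different groups of rational matrices. Each application changes the lattice and the region over which we sum. Passing to a limit on the adeles lets us treat all lattices and regions at once.

Let $\Zh:=\prod_p\Z_p$ and $\A:=\R\times\bigcup_{m\in\N}m^{-1}\Zh$. We give $\A$ the product of Lebesgue measure and the Haar measure in which $\Zh$ has mass one. The group $GL_3(\Q)$ acts on $\A^3$, and it preserves measure by the product formula. Put $\Omega:=\R^3\times\Zh^3$, so that $\A^3=\bigcup_mm^{-1}\Omega$.

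Fix a sequence of real numbers $P_i\to\infty$ and a non-principal ultrafilter on the indices $i$. From now on $\lim$ denotes the limit along this ultrafilter. A \emph{family} is a sequence $F=(F_i)$ of real-valued functions which are bounded uniformly in $i$. We usually omit the index.

For any continuous compactly supported $\Phi$ on $\A^3$ we have
\[
\lim P^{-3}\sum_{v\in\Q^3}\Phi(v/P,v)=\int\Phi.
\]
Indeed, when $\Phi$ is a function on $\R^3$ times the indicator of a coset of $m\Zh^3$, the left side is a limit of Riemann sums, and the general case follows by approximation. Inserting a family $F$ on $\Q^3$ into the sum thus gives a functional of $\Phi$ which is bounded in the $L^1$ norm. Hence there is a unique $\ang F\in L^\infty(\A^3)$ such that
\begin{equation}\label{limit}
\lim P^{-3}\sum_{v\in\Q^3}F(v)\Phi(v/P,v)=\int\ang F\,\Phi.
\end{equation}
By approximation from above and below, \eqref{limit} remains true when $\Phi$ is bounded, compactly supported and continuous almost everywhere. The map $F\mapsto\ang F$ is linear and preserves non-negativity, and $\ang1=1$. A change of variables gives
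\begin{equation}\label{equivariance}
\ang{F\circ\gamma}=\ang F\circ\gamma\qquad(\gamma\in GL_3(\Q)).
\end{equation}

\begin{definition}[Recurrent group]
A subgroup $\Gamma\leq GL_3(\Q)$ is \emph{recurrent} if, for almost every $\zeta\in\A^3$, some compact set contains $\gamma\zeta$ for infinitely many $\gamma\in\Gamma$.
\end{definition}

This property is unaffected by conjugation in $GL_3(\Q)$.

\begin{lemma}[Orthogonality criterion]\label{bessel}
Let $\Gamma$ be recurrent and let $F,G$ be families on $\Q^3$. Suppose that
\[
G\circ\gamma=G\quad\text{and}\quad\ang{(F\circ\gamma)F}=0\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
\]
Then $\ang{FG}=0$.
\end{lemma}

\begin{proof}
We may assume that $|F|,|G|\leq1$. Put $\psi:=\ang{FG}$. By \eqref{equivariance} we have $\ang{(F\circ\gamma)G}=\psi\circ\gamma$, and $\ang{(F\circ\gamma)(F\circ\gamma')}=0$ when $\gamma\neq\gamma'$. Let $c_\gamma$ be rational numbers, all but finitely many of them zero. Then almost everywhere
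\[
0\leq\Big\langle\Big(G-\sum_\gamma c_\gamma\,F\circ\gamma\Big)^2\Big\rangle\leq1-2\sum_\gamma c_\gamma\,\psi\circ\gamma+\sum_\gamma c_\gamma^2.
\]
There are countably many choices of $(c_\gamma)$, so for almost every $\zeta$ all of these inequalities hold at once. Letting $c_\gamma$ approach $\psi(\gamma\zeta)$ shows that $\sum_\gamma\psi(\gamma\zeta)^2\leq1$. Hence for any compact set $\mathcal K$,
\[
\int\psi(\zeta)^2\,\#\{\gamma\in\Gamma:\gamma\zeta\in\mathcal K\}\,d\zeta=\int_{\mathcal K}\sum_\gamma\psi(\gamma^{-1}\zeta)^2\,d\zeta<\infty.
\]
So $\psi$ vanishes at almost every point where the count on the left is infinite. Let $\mathcal K$ run through the sets $[-m,m]^3\times(m!)^{-1}\Zh^3$. Recurrence then gives $\psi=0$.
\end{proof}

We need three kinds of recurrent group. Write $(a,b,s)$ for the coordinates on $\Q^3$.

\begin{lemma}[Recurrence]\label{recurrence}
The following groups are recurrent.
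\begin{enumerate}
\item[(i)] The maps $(a,b,s)\mapsto(a/\mu,\,b,\,\mu s)$ with $\mu\in\Q_{>0}$.
\item[(ii)] The elements of norm one in a quadratic field $\mathbb K$, acting on $\mathbb K\oplus\Q\cong\Q^3$ by multiplication on the first summand.
\item[(iii)] The maps $u_t:(a,b,s)\mapsto(a+tb,\ b,\ s-2ta-t^2b)$ with $t\in\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
These groups commute with scalars, so it suffices to consider points of $\Omega$. In each case we use only group elements lying in a fixed bounded set of real matrices. We therefore need only control the image of a random point of $\Zh^3$.

(i) We use the counting idea behind Erd\H os's multiplication table theorem \cite{Er}. Let $\mathcal S$ be the set of primes $p\leq Z$ which divide $as$ exactly once. These events are independent and have probabilities $2p^{-1}(1-p^{-1})^2$. By Chebyshev's inequality, $|\mathcal S|\geq\frac32\log\log Z$ with probability $1-o(1)$ as $Z\to\infty$.

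Condition on such a set $\mathcal S$, and let $m$ be the product of those primes of $\mathcal S$ which divide $s$. Then $m$ is uniformly distributed among the $2^{|\mathcal S|}$ divisors of $\prod_{p\in\mathcal S}p$. These divisors occupy at most $1+|\mathcal S|\log_2Z$ intervals $[2^j,2^{j+1})$. For fixed $l$, the probability that the interval containing $m$ holds fewer than $l$ divisors is at most
\[
l\,(1+|\mathcal S|\log_2Z)\,2^{-|\mathcal S|}.
\]
This is $o(1)$, since $\frac32\log2>1$. Let $m'$ be any divisor in the same interval as $m$, and put $\mu:=m'/m\in(\frac12,2)$. Then $\mu s\in\Zh$. Also $a/\mu\in\Zh$, because every prime dividing $m'$ but not $m$ divides $a$. Letting $Z\to\infty$, we see that almost surely at least $l$ values $\mu\in(\frac12,2)$ keep the point in $\Zh^3$. This holds for every $l$.

(ii) Identify $\mathcal O_{\mathbb K}\oplus\Z$ with $\Z^3$, and let $\xi$ be a random element of $\widehat{\mathcal O}:=\mathcal O_{\mathbb K}\otimes\Zh$. The primes which split in $\mathbb K$ have divergent reciprocal sum. By the Borel--Cantelli lemma, almost surely $\mathfrak p\mid\xi$ for infinitely many split primes $(p)=\mathfrak p\bar{\mathfrak p}$.

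For each of these, Minkowski's theorem gives a non-zero $\pi\in\mathfrak p$ both of whose conjugates are $O_{\mathbb K}(\sqrt p)$. Then $\pi\bar\pi=mp$ with $0<|m|\leq m_0$, where the integer $m_0$ depends only on $\mathbb K$. In particular both conjugates are $\gg_{\mathbb K}\sqrt p$. The element $\bar\pi/\pi$ therefore has norm one and bounded conjugates. Since $p\mid\bar\pi\xi$, we have
\[
\frac{\bar\pi}{\pi}\,\xi=\frac{\bar\pi}{m}\cdot\frac{\bar\pi\xi}{p}\in\frac1{m_0!}\widehat{\mathcal O}.
\]
For $p>m_0$ the element $\bar\pi/\pi$ has valuation $-1$ at $\mathfrak p$, so infinitely many distinct elements arise.

(iii) By the Borel--Cantelli lemma, almost surely there are infinitely many odd primes $p$ which divide $b$ exactly once and do not divide $a$. For each of them choose $0<j<p$ with $2a+j(b/p)\equiv0\pmod p$, and put $t:=j/p\in(0,1)$. Then $a+tb$ and $s-t(2a+tb)$ both lie in $\Zh$.
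\end{proof}

\section{Pairs of quadratic forms}\label{pairs}

We keep the scales and the ultrafilter of \S\ref{criterion}. In this section a \emph{form} is a non-singular ternary quadratic form over $\Q$.

\begin{definition}[Aperiodic family]
A family $g$ on $\Q$ is \emph{aperiodic} if
\[
\lim P^{-2}\sum_{\substack{n\in u+q\Z\\ n/P^2\in I}}g(n)=0
\]
for all $u\in\Q$, all $q\in\Q_{>0}$ and all bounded intervals $I$.
\end{definition}

If $g$ is aperiodic, then so is $n\mapsto g(\alpha n+\beta)$ for any rationals $\alpha\neq0$ and $\beta$.

\begin{definition}[Orthogonal forms]
For forms $Q_1,Q_2$ we write $Q_1\perp Q_2$ if $\ang{(f\circ Q_1)(g\circ Q_2)}=0$ for every family $f$ and every aperiodic family $g$ on $\Q$.
\end{definition}

This relation is unchanged if we multiply either form by a non-zero rational. By \eqref{equivariance}, it is also unchanged if we apply the same invertible rational substitution to both. Taking $F=g\circ Q_2$ and $G=f\circ Q_1$ in Lemma \ref{bessel} gives the following rule.

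\begin{corollary}[Reduction rule]\label{rule}
Suppose that a recurrent group $\Gamma$ preserves $Q_1$, and that $Q_2\circ\gamma\perp Q_2$ for all $\gamma\in\Gamma\setminus\{1\}$. Then $Q_1\perp Q_2$.
\end{corollary}

We start from the form $Q_0:=a^2+bs$, which is preserved by the maps $u_t$.

\begin{lemma}[Fourfold contact]\label{base}
For every non-zero $c\in\Q$ we have $Q_0\perp Q_0+cb^2$.
\end{lemma}

\begin{proof}
Substituting $(mb,s/m)$ for $(b,s)$, we may assume that $c\in\Z$. Let $|f|,|g|\leq1$, with $g$ aperiodic, and put $\psi:=\ang{f(Q_0)g(Q_0+cb^2)}$. The function $\zeta\mapsto\psi(\zeta/m)$ arises in the same way from $f(n/m^2)$ and $g(n/m^2)$. So it suffices to show that $\psi$ vanishes on $\Omega$. By the symmetry $(b,s)\mapsto(-b,-s)$, we need only treat the part $\Omega^+$ on which the real component of $b$ is positive.

Consider the sets
\[
E=\{(a,b,s)\in\Omega:\ a\in B_1,\ b\in B_2,\ a^2+bs\in B_3\},
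\]
where each $B_j\subset\R\times\Zh$ is the product of a bounded interval $I_j$ and a residue class to a common modulus $M$, and the closure of $I_2$ lies in $(0,\infty)$. These sets are relatively compact and have null boundary. Their collection is closed under intersection, and countably many of them cover $\Omega^+$. Off the null set where some component of $b$ vanishes, $s$ is a Borel function of $(a,b,a^2+bs)$. The sets $E$ therefore generate the Borel subsets of $\Omega^+$ up to null sets, and it suffices to prove that $\int_E\psi=0$ for each of them.

By dominated convergence we may replace the indicator of $I_1$ by a smooth function $\chi$. Put $n=a^2+bs$ in \eqref{limit}. The integral becomes $\lim P^{-3}S$, with $S$ as in \eqref{S}. Here the condition imposed by $B_3$ is absorbed into $f$, and $g$ is restricted to $\Z\cap[-HP^2,HP^2]$ for a large constant $H$.

For fixed $R$, this restriction of $g$ satisfies $\lim P^{-2}\sup_{\Maj(R)}|\hat g|=0$. To see this, split its support into classes modulo $R!$ and into intervals of length $\eps P^2$. For $\theta\in\Maj(R)$ the function $e(\theta n)$ varies by $O(\eps R)$ on each piece, and aperiodicity applies to each of the finitely many pieces. Proposition \ref{major control} now gives $\lim P^{-3}S=0$.
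\end{proof}

Let $\mathcal T$ be the set of forms $bs+B(a,b)$, where $B$ is a binary quadratic form with $B(1,0)\neq0$. This condition on $B$ is equivalent to non-singularity.

\begin{lemma}[Tangent conics]\label{tangent}
If $Q_1,Q_2\in\mathcal T$ are distinct, then $Q_1\perp Q_2$.
\end{lemma}

\begin{proof}
The difference $\Delta(a,b):=Q_2-Q_1$ is a non-zero binary form. We induct on its degree in $a$. Write $Q_1=bs+\kappa a^2+b\,l(a,b)$ with $l$ linear. Substitute $\kappa s-l(a,b)$ for $s$ and divide both forms by $\kappa$. This keeps them in $\mathcal T$ and only rescales $\Delta$, so we may assume that $Q_1=Q_0$.

If $\Delta$ has degree zero in $a$, then Lemma \ref{base} applies. Otherwise let $t\neq0$. Then $Q_2\circ u_t$ lies in $\mathcal T$, and
\[
Q_2\circ u_t-Q_2=\Delta(a+tb,b)-\Delta(a,b)
\]
is non-zero and of smaller degree in $a$. By induction $Q_2\circ u_t\perp Q_2$. We conclude by Corollary \ref{rule} and Lemma \ref{recurrence}(iii).
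\end{proof}

\begin{lemma}[Conics with a common point]\label{common}
If $Q_1,Q_2$ are non-proportional forms with a common non-trivial rational zero, then $Q_1\perp Q_2$.
\end{lemma}

\begin{proof}
Move the zero to $(0,0,1)$. Then $Q_j=s\,l_j(a,b)+B_j(a,b)$, and the linear forms $l_j$ are non-zero by non-singularity. We may assume that $l_2=b$, so that $Q_2\in\mathcal T$. If $l_1$ is a multiple of $b$, then a multiple of $Q_1$ lies in $\mathcal T$ and Lemma \ref{tangent} applies.

Otherwise we may take $l_1=a$. Adding a linear form in $a,b$ to $s$ keeps $Q_2$ in $\mathcal T$, and lets us assume that $Q_1=as+\kappa b^2$. This form is preserved by the maps $\gamma_\mu$ of Lemma \ref{recurrence}(i). Moreover
\[
\mu^{-1}\,Q_2\circ\gamma_\mu=bs+\mu^{-1}B_2(a/\mu,b)
\]
lies in $\mathcal T$, and its coefficient of $a^2$ is $\mu^{-3}B_2(1,0)$. For $\mu\neq1$ it therefore differs from $Q_2$. We conclude by Lemma \ref{tangent} and Corollary \ref{rule}.
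\end{proof}

\begin{theorem}[General pairs]\label{general}
If $Q_1,Q_2$ are non-proportional forms and $Q_2$ is isotropic, then $Q_1\perp Q_2$.
\end{theorem}

\begin{proof}
Let $v_0\neq0$ be a rational zero of $Q_2$. By Lemma \ref{common} we may assume that $Q_1(v_0)\neq0$. Then $\Q^3=\Pi\oplus\Q v_0$, where $\Pi$ is the orthogonal complement of $v_0$ with respect to $Q_1$. The restriction of $Q_1$ to $\Pi$ is non-singular. It is therefore either a product of two independent rational linear forms, or a multiple of the norm form of a quadratic field. Lemma \ref{recurrence}(i) or (ii) provides a recurrent group $\Gamma\leq SL_3(\Q)$ which preserves $Q_1$ and $\Pi$ and fixes $v_0$. No element $\gamma\neq1$ of $\Gamma$ has eigenvalue $1$ on $\Pi$.

For such $\gamma$, the forms $Q_2\circ\gamma$ and $Q_2$ both vanish at $v_0$. Suppose that they are proportional. Comparing determinants shows that they are equal. Then $\gamma$ preserves the linear form $v\mapsto Q_2(v+v_0)-Q_2(v)$. This linear form is non-zero and vanishes at $v_0$, so its restriction to $\Pi$ is non-zero. Hence $\gamma$ has eigenvalue $1$ on $\Pi$, a contradiction.

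Lemma \ref{common} now gives $Q_2\circ\gamma\perp Q_2$, and Corollary \ref{rule} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{correlation}]
Taking real and imaginary parts, we may assume that $f$ and $g$ are real. If the theorem fails, there are $\eps>0$, scales $P_i\to\infty$ and functions $f_i$ for which the sum has modulus at least $\eps P_i^3$. Extend all functions by zero to $\Q$. The constant sequence $g$ is an aperiodic family. Theorem \ref{general} then contradicts \eqref{limit}, applied with $\Phi$ the indicator of $(0,1]^3\times\Zh^3$.
\end{proof}

\section{Controlling the count of triples}\label{control}

For the rest of the paper, $\phi$ is as in Theorem \ref{colouring}. Write $\phi(t)=\ell(t+\tau)^2+\kappa$, where $\ell\in\N$ and the denominators of $\tau,\kappa\in\Q$ divide $4\ell$. For $t=(t_1,t_2,t_3)$, let $x_1(t),x_2(t),x_3(t)$ be the solution of
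\[
x_2+x_3=\phi(t_1),\qquad x_3+x_1=\phi(t_2),\qquad x_1+x_2=\phi(t_3).
\]
In terms of the forms \eqref{forms},
\begin{equation}\label{affine}
x_j(t)=\tfrac12\big(\ell X_j(v)+\kappa\big),\qquad v:=t+(\tau,\tau,\tau).
\end{equation}
Functions on $\Z\cap(N/2,N]$ are extended by zero to $\Q$. For three such functions, define
\[
\Lambda(f_1,f_2,f_3):=\sum_{t\in\N^3}f_1(x_1(t))\,f_2(x_2(t))\,f_3(x_3(t)).
\]

Given $q\in\N$, cut $(N/2,N]$ into $q$ intervals of equal length, and cut each interval into its residue classes modulo $q$. We call the resulting sets \emph{cells}. Let $f^{(q)}$ be the function obtained by averaging $f$ over each cell.

\begin{proposition}[Reduction to cells]\label{cells}
For any $\eps>0$ and $W\in\N$ there is a multiple $q$ of $W$ such that, for all large $N$ and all $f_1,f_2,f_3:\Z\cap(N/2,N]\to[0,1]$,
\[
\big|\Lambda(f_1,f_2,f_3)-\Lambda\big(f_1^{(q)},f_2^{(q)},f_3^{(q)}\big)\big|\leq\eps N^{3/2}.
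\]
\end{proposition}

\begin{proof}
Suppose not. Then for each $i$ there is a counterexample with $q=W\cdot i!$ and $N=N_i\geq q^3$. Put $P_i:=N_i^{1/2}$, and regard the counterexamples as families.

Each family $f_j-f_j^{(q)}$ is aperiodic. Indeed, it has sum zero on every cell. For large $i$, the integers of $(N/2,N]$ lying in a fixed progression and in a given interval form a union of cells, together with $O(N/q)$ further points.

Let $g_1,g_2,g_3$ be any families on $\Q$, with $g_1$ aperiodic. We claim that
\begin{equation}\label{triple}
\ang{(g_1\circ X_1)(g_2\circ X_2)(g_3\circ X_3)}=0.
\end{equation}
In the coordinates \eqref{coordinates}, the maps $\gamma:(\xi,\eta)\mapsto(\mu\xi,\eta/\mu)$ with $\mu\in\Q_{>0}$ form a recurrent group, by Lemma \ref{recurrence}(i). They preserve $X_2$ and $X_3$. The form $X_1$ is isotropic, and $X_1\circ\gamma$ is not proportional to it when $\mu\neq1$. So $X_1\circ\gamma\perp X_1$ by Theorem \ref{general}, and Lemma \ref{bessel} gives \eqref{triple}. By symmetry, \eqref{triple} holds whenever any one of the $g_j$ is aperiodic.

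The difference in the proposition is a sum of three values of $\Lambda$, each having some $f_j-f_j^{(q)}$ as an argument. Every $t$ which contributes has $N<\phi(t_j)\leq2N$ for all $j$. Use \eqref{affine} to write these values of $\Lambda$ as sums over $v$. Now apply \eqref{triple} and \eqref{limit}, with $\Phi$ the indicator of $(0,2]^3\times(\tau+\Zh)^3$. After division by $N^{3/2}$, each of the three values has limit zero. This is a contradiction.
\end{proof}

\section{A local estimate}\label{local}

The modulus in Proposition \ref{cells} is not under our control. We therefore need an estimate which is uniform in the number of its large prime factors.

\begin{lemma}[Local independence]\label{local lemma}
Suppose that every prime factor of $q$ exceeds $w\geq2$. Then for any $F_1,F_2,F_3:\Z/q\Z\to[0,1]$,
\[
\E_{v\in(\Z/q\Z)^3}\prod_{j=1}^3F_j(X_j(v))=\prod_{j=1}^3\E F_j+O(w^{-1/4}).
\]
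The implicit constant is absolute.
\end{lemma}

\begin{proof}
We may assume that $w$ is large. Norms in this proof are $L^2$ norms for the uniform probability measure. Since $q$ is odd we may use the coordinates \eqref{coordinates}. Define
\[
\mathcal A_qF(v):=\E_{\mu\in(\Z/q\Z)^\times}F\big(2\mu^2\xi^2+2\mu^{-2}\eta^2-v_1^2\big).
\]
The maps $(\xi,\eta)\mapsto(\mu\xi,\eta/\mu)$ preserve $X_2$ and $X_3$, so we may replace $F_1\circ X_1$ by $\mathcal A_qF_1$ in the average. By telescoping and symmetry, it suffices to prove that
\begin{equation}\label{local goal}
\|\mathcal A_qF\|^2\ll w^{-1/2}\|F\|^2\qquad\text{for real $F$ with }\E F=0.
\end{equation}

First let $q$ be a power of a prime $p$. Write $F(n)=\sum_\alpha c(\alpha)e(\alpha n)$, where $\alpha$ runs over $q^{-1}\Z/\Z$ and $c(0)=0$. The Gauss sum $G(\alpha):=\E_te(\alpha t^2)$ has modulus $\den(\alpha)^{-1/2}$, where $\den(\alpha)$ is the denominator of $\alpha$. Hence
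\begin{equation}\label{local mean}
|\E\,\mathcal A_qF|=|\E_vF(X_1(v))|\leq\sum_{\alpha\neq0}|c(\alpha)|\den(\alpha)^{-3/2}\ll p^{-1}\|F\|.
\end{equation}
Similarly, the distribution of $X_1$ has density at most $\sum_\alpha\den(\alpha)^{-3/2}\ll1$, so $\|F\circ X_1\|\ll\|F\|$.

Expanding the square gives $\|\mathcal A_qF\|^2=\E_\mu\,\mathcal C(\mu)$, where
\begin{align*}
\mathcal C(\mu)&:=\E_v\,F(2\xi^2+2\eta^2-v_1^2)\,F(2\mu^2\xi^2+2\mu^{-2}\eta^2-v_1^2)\\
&\phantom:=\sum_{\alpha,\beta}c(\alpha)\overline{c(\beta)}\,G(\beta-\alpha)\,G\big(2(\alpha-\mu^2\beta)\big)\,G\big(2(\alpha-\mu^{-2}\beta)\big).
\end{align*}
A proportion $O(1/p)$ of the $\mu$ satisfy $\mu^4\equiv1\pmod p$. For these we use the bound $|\mathcal C(\mu)|\leq\|F\circ X_1\|^2\ll\|F\|^2$.

For the remaining $\mu$, any two of the three linear forms in $(\alpha,\beta)$ are independent modulo $p$. If $(\alpha,\beta)$ has order $p^j$, then at least two of these forms have denominator $p^j$. Each value of the third form arises from at most $p^j$ such pairs. The squared moduli of the products of Gauss sums, taken over all $(\alpha,\beta)\neq0$, thus total at most
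\[
3\sum_{j\geq1}p^{-2j}\cdot p^j\sum_{\alpha\in p^{-j}\Z/\Z}\den(\alpha)^{-1}\leq3\sum_{j\geq1}(j+1)p^{-j}\ll p^{-1}.
\]
By Cauchy--Schwarz, $\mathcal C(\mu)\ll p^{-1/2}\|F\|^2$. We conclude that $\|\mathcal A_qF\|^2\ll p^{-1/2}\|F\|^2$.

Combine this with \eqref{local mean} and the inequality $2p^{-1}|m|\|F\|\leq p^{-3/2}m^2+p^{-1/2}\|F\|^2$. For any real constant $m$ we obtain
\[
\|\mathcal A_q(m+F)\|^2\leq(1+C_0p^{-3/2})m^2+C_0p^{-1/2}\|F\|^2,
\]
with $C_0$ absolute. If $E_0$ denotes the projection onto the constants, this says that
\[
0\leq\mathcal A_q^*\mathcal A_q\leq(1+C_0p^{-3/2})E_0+C_0p^{-1/2}(1-E_0).
\]

For general $q$, the Chinese remainder theorem expresses $\mathcal A_q$ as the tensor product of the operators for its prime power factors. Inequalities between positive semi-definite operators are preserved by tensor products. Assume that $w\geq C_0^2$. On functions of mean zero, the tensor product of the upper bounds then has norm at most $C_0w^{-1/2}\prod_p(1+C_0p^{-3/2})$. This proves \eqref{local goal}.
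\end{proof}

\section{Deduction of the density and colouring results}\label{deduction}

\begin{proof}[Proof of Theorem \ref{density}]
Choose $t_0\in\Z$ with $\phi(t_0)$ even. Replacing $t_0$ by $t_0+2$ if necessary, we may assume that $\phi'(t_0)\neq0$. Put $x_0:=\phi(t_0)/2$, and let $w\geq2\ell$ be large in terms of $\delta$. By Hensel's lemma, $\phi(\Z_p)$ contains a neighbourhood of $2x_0$ for each prime $p$. Hence there is a positive integer $W$, with no prime factor exceeding $w$, such that
\begin{equation}\label{hensel}
n\in\Z,\quad n\equiv2x_0\pmod W\qquad\Longrightarrow\qquad n\in\phi(\Z_p)\ \text{ for all }p\leq w.
\end{equation}

Put $f_j:=1_{A_j}$. We show that there is a constant $c_\phi>0$, depending only on $\phi$, such that for every multiple $q$ of $W$ and all $N$ large in terms of $q$,
\begin{equation}\label{main term}
\Lambda\big(f_1^{(q)},f_2^{(q)},f_3^{(q)}\big)\geq c_\phi\,\delta^3W^{-3}N^{3/2}.
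\end{equation}
Write $q=q_1q_2$, where the prime factors of $q_1$ are at most $w$ and those of $q_2$ exceed $w$. Then $W\mid q_1$. A cell is specified by one of the $q$ intervals $I$, a residue $u\bmod q_1$ and a residue modulo $q_2$. For fixed $I$ and $u$, the values of $f_j^{(q)}$ define a function $F_{j,I,u}:\Z/q_2\Z\to[0,1]$.

Fix intervals $I_1,I_2,I_3$ and integers $u_1,u_2,u_3\in[q_1]$, with each $u_j\equiv x_0\pmod W$. By \eqref{hensel} there is a class of $t$ modulo $2q_1$ on which
\[
\phi(t_1)\equiv u_2+u_3,\qquad\phi(t_2)\equiv u_3+u_1,\qquad\phi(t_3)\equiv u_1+u_2\pmod{2q_1}.
\]
On this class, $x_j(t)$ is an integer congruent to $u_j$ modulo $q_1$.

Next consider the region of $t\in(0,\infty)^3$ on which $x_j(t)\in I_j$ for all $j$. It maps onto $I_1\times I_2\times I_3$, with Jacobian of modulus $\frac12\phi'(t_1)\phi'(t_2)\phi'(t_3)\ll_\phi N^{3/2}$. Its volume is therefore $\gg_\phi q^{-3}N^{3/2}$. Its boundary lies on six quadric surfaces inside a box of side $O_\phi(N^{1/2})$, so it meets $O_\phi(N)$ lattice unit cubes. For large $N$, each class modulo $2q$ thus has $\gg_\phi q^{-6}N^{3/2}$ points in the region.

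Summing over $t\bmod q_2$, we see that our choice of the $I_j$ and $u_j$ contributes
\[
\gg_\phi\frac{N^{3/2}}{q^3q_1^3}\ \E_{t\bmod q_2}\prod_{j=1}^3F_{j,I_j,u_j}(x_j(t))
\]
to the left side of \eqref{main term}. Since $q_2$ is coprime to $2\ell$, the affine maps in \eqref{affine} are bijections modulo $q_2$. By Lemma \ref{local lemma}, the average equals $\prod_j\E F_{j,I_j,u_j}+O(w^{-1/4})$.

There are $qq_1/W$ choices for each pair $(I_j,u_j)$. The cells have asymptotically equal sizes, so the mean of $\E F_{j,I_j,u_j}$ over these choices is at least $\delta-o(1)$. Summing over all choices gives
\[
\Lambda\big(f_1^{(q)},f_2^{(q)},f_3^{(q)}\big)\gg_\phi W^{-3}N^{3/2}\big(\delta^3-O(w^{-1/4})-o(1)\big).
\]
This proves \eqref{main term}, provided that $w$ is large enough in terms of $\delta$.

Now apply Proposition \ref{cells} with $\eps=\frac12c_\phi\delta^3W^{-3}$, and use \eqref{main term} for the modulus $q$ that it provides. We obtain $\Lambda(f_1,f_2,f_3)\geq\eps N^{3/2}$. For large $N$, the polynomial $\phi$ takes each value exceeding $N$ at most once on $\N$. Distinct $t$ therefore give distinct triples, and the theorem follows.
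\end{proof}

\begin{proof}[Proof of Theorems \ref{squares} and \ref{colouring}]
Apply Theorem \ref{density} with $\delta=1/r$. Some colour class meets $\mathcal X$ in a set $A$ of at least $|\mathcal X|/r$ elements. Taking $A_1=A_2=A_3=A$ gives $\gg_{\phi,r}N^{3/2}$ monochromatic triples whose pairwise sums lie in $\phi(\N)$. A triple with two equal entries has two equal sums, so there are only $O_\phi(N)$ such triples. Discarding them proves Theorem \ref{colouring}. Theorem \ref{squares} is the case $\phi(t)=t^2$.
\end{proof}

\end{document}
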